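\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\meas}{meas}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Biquadratic hypersurfaces in few variables]{Rational points on biquadratic hypersurfaces\\ in few variables}
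\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\em Mathematics Subject Classification.} 11D45 (11G35, 11H06, 11P55)}

\begin{abstract}
The Manin--Peyre conjecture is proved, with a power saving, for every smooth hypersurface of bidegree $(2,2)$ in $\PP^{n-1}\times\PP^{n-1}$ with $n\geq 9$. Browning and Hu required $n\geq 36$. The proof combines the circle method with a mean value estimate for quadratic exponential sums that is uniform in the coefficients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F(\x;\y)$ be an integral form which is quadratic in $\x=(x_1,\dots,x_m)$ and quadratic in $\y=(y_1,\dots,y_n)$, and suppose that the hypersurface
$$
\cX:\quad \{F(\x;\y)=0\}\subset \PP^{m-1}\times\PP^{n-1}
$$
is smooth. If a rational point is represented by primitive integer vectors $\x,\y$, its anticanonical height is $|\x|^{m-2}|\y|^{n-2}$, with $|\cdot|$ the maximum norm. For $U\subset\cX$ open, let $N_U(B)$ count the points of $U(\QQ)$ of height at most $B$. The conjectures of Manin \cite{FMT} and Peyre \cite{P} predict that
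\begin{equation}\label{eq:manin}
N_U(B)\sim cB\log B
\end{equation}
for a suitable $U$, where $c$ is an explicit product of local densities. In small dimension one may have to discard a thin set, as in the work of Browning and Heath-Brown \cite{BHB} on bidegree $(1,2)$.

Schindler \cite{S} treats all bidegrees $(d_1,d_2)$ with $d_1,d_2\geq2$, and her theorem gives \eqref{eq:manin} for $\min\{m,n\}>193$. Browning and Hu \cite{BH} obtained \eqref{eq:manin} for $m=n>35$, and theirs is the result quoted for bidegree $(2,2)$ in the later papers of Hochfilzer \cite{Ho} and Browning--Verzobio \cite{BV}. For the diagonal forms $\sum a_ix_i^2y_i^2$, which are singular, Blomer and Br\"udern \cite{BB} need only $n\geq5$.

We use the same open set as \cite{BH}. Fixing $\x$ in $F$ gives a quadratic form $F_\x$ in $\y$, fixing $\y$ gives a quadratic form $F_\y$ in $\x$, and
\begin{equation}\label{eq:U}
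U=\{(x,y)\in\cX:\det(F_\x)\det(F_\y)\neq0\}.
\end{equation}
Our main theorem replaces $n>35$ by $n>8$. It also provides a second main term and a power saving, and it allows the two factors to differ.

\begin{thm}\label{t:1}
Let $\cX\subset\PP^{m-1}\times\PP^{n-1}$ be a smooth hypersurface of bidegree $(2,2)$ over $\QQ$, where $m,n\geq8$ and $(m,n)\neq(8,8)$. Let $U$ be given by \eqref{eq:U}. Then there exist $c'\in\RR$ and $\delta>0$ such that
$$
N_U(B)=cB\log B+c'B+O(B^{1-\delta}),
$$
where $c$ is Peyre's constant.
\end{thm}

When $|\x|$ and $|\y|$ both have size $Y$, the circle method has to save a factor $Y^4$, while square-root cancellation in the sum over $\y$ saves $Y^{n/2}$. So $n>8$ is the natural limit for a power saving obtained by taking absolute values of these sums. One expects \eqref{eq:manin} to persist at least down to $m=n=5$, and we do not prove this. At the boundary $m=n=8$ we obtain the conjectured lower bound, with the right constant, but the upper bound loses a factor $B^\ve$.

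\begin{thm}\label{t:8}
Let $\cX\subset\PP^7\times\PP^7$ be a smooth hypersurface of bidegree $(2,2)$ over $\QQ$. For any $\lambda\in(0,\frac12)$, the points with $\min\{|\x|,|\y|\}^6\leq B^\lambda$ contribute $2\lambda cB\log B+O_\lambda(B)$ to $N_U(B)$. Moreover, for any $\ve>0$,
$$
(c+o(1))B\log B\leq N_U(B)\ll_\ve B^{1+\ve}.
$$
\end{thm}

As in \cite{S} and \cite{BH}, we first count solutions with $|\x|\leq X$ and $|\y|\leq Y$, and then apply the hyperbola method of \cite{BB}. Browning and Hu work with one quadric $F_\x=0$ at a time when $X$ is below roughly $Y^{1/3}$. Beyond that they rely on repeated Weyl differencing, which is what makes $n$ large. We shall work with one quadric at a time all the way up to $X=Y$, so that the variables may be as small as the square root of the coefficients.

The estimate that permits this is proved in \S\ref{s:2}. Following G\"otze \cite{G} and Buterus, G\"otze, Hille and Margulis \cite{BGHM}, we bound a quadratic exponential sum by the height of a lattice, and we study moments of this height by a recursion of the kind introduced by Eskin, Margulis and Mozes \cite{EMM}. In \cite{BGHM} the critical moment is $2/n$. The new step is to run the recursion with Hecke correspondences at a prime $p$, and to average over $p$. A given sublattice can usually be strongly contracted at only a few primes, and this raises the critical moment to $4/n$. The device is reminiscent of amplification \cite{IS}. For a recent use of theta functions at the square-root barrier, in the setting of a fixed system of quadratic forms, see Kim and Yeon \cite{KY}. In \S\ref{s:3} we show that $F_\x$ is seldom close to having corank four, and the two theorems are deduced in \S\ref{s:4}.

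\section{Quadrics and lattices}\label{s:2}

Let $n\geq8$ and let $Q(\y)=\frac12\y^TM\y$ be a non-singular integral quadratic form, with Hessian matrix $M$. We write $\|\cdot\|$ for the Euclidean norm and for the associated operator norm. Let $d_1\mid\dots\mid d_n$ be the elementary divisors of $M$ and let $s_1\geq\dots\geq s_n$ be its singular values. Fix a real number $A\geq s_1$, so that $A\geq1$, and put
\begin{equation}\label{eq:G}
G=d_{n-3}A/s_{n-3}\geq1.
\end{equation}
This measures how close $M$ comes to having corank four, at all places together.

For $\alpha\in\RR$ and $Y\geq1$ define a Euclidean norm on $\RR^n\times\RR^n$ by
$$
\|(\bh,\bk)\|_{\alpha,Y}^2=Y^{-2}\|\bh\|^2+Y^2\|\bk-\alpha M\bh\|^2.
$$
If $V\subset\QQ^{2n}$ is a subspace, let $\Delta(V)=\Delta_{\alpha,Y}(V)$ be the covolume of $V\cap\ZZ^{2n}$ for this norm, with $\Delta(0)=1$. Our height function is
$$
\Phi(\alpha,Y)=\max_V\Delta_{\alpha,Y}(V)^{-1},
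$$
which has period $1$ in $\alpha$. The goal of this section is the following estimate.

\begin{thm}\label{t:2}
Let $\frac72\leq b\leq4$ and $\ve>0$. If $Y\geq G$, then
$$
\int_0^1\Phi(\alpha,Y)^{b/n}\dd\alpha\ll(AY)^\ve\left(1+\frac{GY^{b-2}}{A}\right).
$$
\end{thm}

We put $\beta=b/n\leq\frac12$. Implied constants in this section may depend on $n$, $b$ and $\ve$, but never on $Q$. Throughout the paper the small positive numbers $\ve$ and $\delta$ need not be the same at each occurrence, and boxes have sides parallel to the axes.

\subsection{The height function}

For a box $\cB\subset[-1,1]^n$ let
$$
S_Q(\alpha)=\sum_{\y\in Y\cB\cap\ZZ^n}e(\alpha Q(\y)).
$$
The first lemma is the classical Weyl inequality, phrased as in \cite{G,BGHM}.

\begin{lem}\label{lem:weyl}
We have $S_Q(\alpha)\ll Y^{n/2+\ve}\Phi(\alpha,Y)^{1/2}$, uniformly in $\cB$.
\end{lem}

\begin{proof}
With $\langle\cdot\rangle$ denoting the distance to the nearest integer, differencing gives
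$$
|S_Q(\alpha)|^2\ll\sum_{|\bh|\leq2Y}\prod_{i=1}^n\min\{Y,\langle\alpha(M\bh)_i\rangle^{-1}\}.
$$
Cut $(\RR/\ZZ)^n$ into cubes of side $1/\lceil Y\rceil$. If $\alpha M\bh$ and $\alpha M\bh'$ lie in the same cube, then $\|(\bh-\bh',\bk)\|_{\alpha,Y}\ll1$ for some $\bk\in\ZZ^n$. The number of lattice vectors of norm $O(1)$ is $O(\prod_i\max\{1,\lambda_i^{-1}\})$, where the $\lambda_i$ are the successive minima. This is $O(\Phi)$, because vectors realising the first $j$ minima span a space with $\Delta(V)\leq\lambda_1\cdots\lambda_j$. Summing over the cubes gives $|S_Q(\alpha)|^2\ll(Y\log2Y)^n\Phi$.
\end{proof}

\begin{lem}\label{lem:large}
We have $\Phi(\alpha,Y)\leq Y^n$. If $\Phi(\alpha,Y)>Y^n/K$ with $1\leq K\leq Y$, then there are a positive integer $u\leq K$ and an integer matrix $E$ such that
$$
\|u\alpha M-E\|\leq K/Y^2.
$$
\end{lem}

\begin{proof}
Let $V$ have dimension $j$, and let its projection to the $\bh$-coordinates have dimension $i\leq\min\{j,n\}$. The part of $V\cap\ZZ^{2n}$ with $\bh=\0$ has covolume at least $Y^{j-i}$, and the quotient by this part has covolume at least $Y^{-i}$. Hence $\Delta(V)\geq Y^{j-2i}\geq Y^{-n}$.

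If $\Delta(V)<KY^{-n}$, then $i=j=n$, and $V$ is the graph of a rational matrix $Z$. Let $u$ be the index of $\{\bh\in\ZZ^n:Z\bh\in\ZZ^n\}$ in $\ZZ^n$. Then $E=uZ$ is integral, and
$$
Y^n\Delta(V)=u\det\big(I+Y^4(Z-\alpha M)^T(Z-\alpha M)\big)^{1/2}\geq u\max\{1,Y^2\|Z-\alpha M\|\}.
$$
The second assertion follows.
\end{proof}

These two lemmas and the case $b=4$ of Theorem \ref{t:2} show that
\begin{equation}\label{eq:L1}
\int_0^1|S_Q(\alpha)|\dd\alpha\ll(AY)^\ve\left(Y^{n-4}+GY^{n-2}/A\right)\qquad(Y\geq G).
\end{equation}
For bounded $G$ and $A\leq Y^2$ this is essentially the expected number of zeros of $Q$.

\subsection{Hecke correspondences}

For a prime $p$ and $c\in\ZZ$ consider the automorphism
$$
\pi_{p,c}(\bh,\bk)=(p\bh,\bk+cM\bh)
$$
of $\QQ^{2n}$. Let $V$ be a subspace and $L=V\cap\ZZ^{2n}$. We write $\kappa_{p,c}(V)$ for the dimension of the kernel of the map $L/pL\to\FF_p^n$ given by $(\bh,\bk)\mapsto\bk+cM\bh$.

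\begin{lem}\label{lem:hecke}
Let $j=\dim V$ and $\kappa=\kappa_{p,c}(V)$. Then $|\kappa-j/2|\leq n/2$ and
$$
\Delta_{(\alpha+c)/p,\,Y\sqrt p}(\pi_{p,c}V)=p^{j/2-\kappa}\Delta_{\alpha,Y}(V).
$$
If $p\nmid\det M$, then $\kappa_{p,c}(V)>j/2$ for at most one $c$ modulo $p$.
\end{lem}

\begin{proof}
The inequality follows from $\max\{0,j-n\}\leq\kappa\leq\min\{j,n\}$. Writing $\pi=\pi_{p,c}$, one checks that
$$
\|\pi(\bh,\bk)\|_{(\alpha+c)/p,\,Y\sqrt p}=\sqrt p\,\|(\bh,\bk)\|_{\alpha,Y}.
$$
Moreover,
$$
V\cap\pi^{-1}\ZZ^{2n}=p^{-1}\{(\bh,\bk)\in L:\bk+cM\bh\equiv\0\bmod p\},
$$
and this lattice contains $L$ with index $p^\kappa$. This gives the formula. If $p\nmid\det M$, the kernels belonging to two different values of $c$ meet trivially, so their dimensions sum to at most $j$.
\end{proof}

For $r\in\QQ$ put $V_r=\{(\bh,rM\bh):\bh\in\QQ^n\}$. We call a subspace $V$ \emph{major} if
\begin{equation}\label{eq:major}
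2\dim(V\cap V_r)-\dim V>2/\beta
\end{equation}
for some $r\in\QQ$. The other subspaces are strongly contracted at very few primes.

\begin{lem}\label{lem:few}
Let $T\geq2$ and $0\leq\alpha\leq1$. Suppose that $V$ has dimension $j$, is not major, and satisfies $\Delta_{\alpha,Y}(V)\leq(2T)^n$. Then there are only $O(\log(AYT)/\log T)$ primes $p>T$ such that $\kappa_{p,c}(V)>j/2+1/\beta$ for some $c$.
\end{lem}

\begin{proof}
The standard norm on $\RR^{2n}$ is at most $3AY\|\cdot\|_{\alpha,Y}$. Hence $V\cap\ZZ^{2n}$ has a basis with entries $O((AYT)^{2n})$. Let $L_1$ and $L_2$ be the $n\times j$ matrices formed by the $\bh$-parts and the $\bk$-parts of this basis. Let $\kappa_0$ be the least integer exceeding $j/2+1/\beta$. We may assume $\kappa_0\leq j$. Let $P_i\in\ZZ[z]$ be the minors of $L_2+zML_1$ of order $j-\kappa_0+1$. Then $\kappa_{p,c}(V)\geq\kappa_0$ precisely when $p\mid P_i(c)$ for all $i$.

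Suppose that the $P_i$ have a common zero $z\in\CC$. Then $V\otimes\CC$ meets the graph of $-zM$ in dimension at least $\kappa_0>j/2$. Two such graphs meet trivially, so $z$ is unique. It is therefore fixed by every automorphism of $\CC$, and so is rational. But then $V$ is major, contrary to assumption.

Thus $\sum R_iP_i=1$ for some $R_i\in\QQ[z]$ of degree at most $n$. Solving for their coefficients by Cramer's rule, we find a non-zero integer $R$ in the ideal of $\ZZ[z]$ generated by the $P_i$, with $\log|R|\ll\log(AYT)$. Every prime in question divides $R$.
\end{proof}

\subsection{The major subspaces}

Let $\Psi(\alpha,Y)$ be the maximum of $\Delta_{\alpha,Y}(V)^{-1}$ over major subspaces $V$. This function can be integrated directly.

\begin{lem}\label{lem:psi}
If $Y\geq G$ and $1\leq Y_0\leq Y$, then
$$
\int_0^1\Psi(\alpha,Y_0)^\beta\dd\alpha\ll1+(AY)^\ve GY^{b-2}/A.
$$
\end{lem}

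\begin{proof}
Let $r=a/q$ in lowest terms and $\theta=\alpha-r$. Put
$$
q_i=q/\gcd(q,d_i),\qquad t_i=(1+Y_0^4\theta^2s_i^2)^{1/2},\qquad \rho_i=q_it_i.
$$
Then $q_{i+1}\mid q_i$ and $t_{i+1}\leq t_i$. It follows from \eqref{eq:G} that $\rho_1\leq G\rho_{n-3}$.

By means of $\bh$ we identify $V_r\cap\ZZ^{2n}$ with $\{\bh\in\ZZ^n:q\mid M\bh\}$, which is $\bigoplus q_i\ZZ$ in a suitable basis of $\ZZ^n$. In orthonormal eigencoordinates for $M$, the square of the norm is $\sum(t_i/Y_0)^2h_i^2$. Passing to the $\kappa$-th exterior power, we see that every sublattice of rank $\kappa$ has covolume at least $Y_0^{-\kappa}\rho_{n-\kappa+1}\cdots\rho_n$.

In the same way, $\z=\bk-rM\bh$ identifies $\ZZ^{2n}/(V_r\cap\ZZ^{2n})$ with $\ZZ^n+rM\ZZ^n$, which is $\bigoplus q_i^{-1}\ZZ$ in a suitable basis of $\ZZ^n$. The square of the quotient norm is
$$
\min_{\bh\in\RR^n}\left(Y_0^{-2}\|\bh\|^2+Y_0^2\|\z-\theta M\bh\|^2\right)=\sum(Y_0/t_i)^2z_i^2,
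$$
again in eigencoordinates. So a sublattice of rank $\lambda$ in the quotient has covolume at least $Y_0^\lambda/(\rho_1\cdots\rho_\lambda)$.

Now let $V$ satisfy \eqref{eq:major}, and put $\kappa=\dim(V\cap V_r)$, $\lambda=\dim V-\kappa$ and $w=\kappa-\lambda$. Then $n\geq w>2/\beta\geq n/2$, and in particular $w\geq5$. The two lower bounds give
$$
\Delta(V)^{-1}\leq Y_0^w\,\frac{\rho_1\cdots\rho_\lambda}{\rho_{n-\kappa+1}\cdots\rho_n}.
$$
After cancelling common factors, $l=\min\{\lambda,n-\kappa\}$ factors remain in the numerator, and the last $l+w$ remain in the denominator. Since $l\leq l_w=\lfloor(n-w)/2\rfloor$, we obtain
$$
\Delta(V)^{-1}\leq\Psi_{w,r}(\alpha),\qquad\text{where}\quad\Psi_{w,r}(\alpha)=Y_0^wG^{l_w}\rho_{n-3}^{3-w}\rho_n^{-3}.
$$

Let $\gamma_w=\max\{\beta,1/(w-3)\}$. We claim that
\begin{equation}\label{eq:exp}
(w+l_w)\gamma_w\leq b.
\end{equation}
This is clear if $\gamma_w=\beta$, since $w+l_w\leq n$. Otherwise we use $l_w<w/2$, which shows that $(w+l_w)/(w-3)$ is at most $\frac72$ for $w=5$ and at most $3$ for $w\geq6$.

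Put $\gamma=\gamma_w+\ve$, so that $(w-3)\gamma>1$ and $w\gamma>2$. Then $\Psi^\beta\leq1+\sum_w\sum_r\Psi_{w,r}^\gamma$, and
$$
\sum_{r\in\QQ}\int_0^1\Psi_{w,r}^\gamma\dd\alpha\leq(Y_0^wG^{l_w})^\gamma\sum_{q=1}^\infty q\,q_{n-3}^{-(w-3)\gamma}q_n^{-3\gamma}\int_\RR t_{n-3}^{-(w-3)\gamma}\dd\theta.
$$
The integral is $O(Y_0^{-2}s_{n-3}^{-1})$. As $q\leq d_{n-3}q_{n-3}$ and $q_{n-3}\geq q_n$, the summand is at most $d_{n-3}q_n^{1-w\gamma}$. Each value of $q_n$ comes from at most $\tau(d_n)\ll A^\ve$ values of $q$. Hence the right hand side is
$$
\ll A^\ve\,Y_0^{w\gamma-2}G^{l_w\gamma}\,\frac{d_{n-3}}{s_{n-3}}\leq A^\ve\,Y^{(w+l_w)\gamma-2}\,\frac GA,
$$
and \eqref{eq:exp} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:2}}

Let $\eta>0$ be small and put $T=(AY)^\eta$. Implied constants may now depend on $\eta$. Since $\Phi\leq Y^n$, we may assume that $T$ is large. Then the set $\mathscr P$ of primes $p\in(T,2T]$ with $p\nmid\det M$ has $\gg T/\log T$ elements.

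Let $\omega=(3T)^n$. For $V$ of dimension $j$ put
$$
\psi_{\alpha,Y}(V)=\omega^{-j(2n-j)}\Delta_{\alpha,Y}(V)^{-1},\qquad f(\alpha,Y)=\max_V\psi_{\alpha,Y}(V).
$$
Thus $1\leq f\leq\Phi\leq\omega^{n^2}f$. With $J(Y)=\int_0^1f(\alpha,Y)^\beta\dd\alpha$, we shall prove that
\begin{equation}\label{eq:rec}
J(Y_0\sqrt T)\ll(\log T)J(Y_0)+T^2\int_0^1\Psi(\alpha,Y_0)^\beta\dd\alpha\qquad(1\leq Y_0\leq Y).
\end{equation}

Fix $\alpha\in[0,1]$, write $\psi$ and $f$ for the values at $(\alpha,Y_0)$, and let $\mathscr V$ be the set of subspaces with $\psi(V)\geq(2T)^{-n}f$. We have the standard inequality
$$
\Delta(V\cap V')\Delta(V+V')\leq\Delta(V)\Delta(V')
$$
(see \cite[Lemma 5.6]{EMM}). If two distinct members $V,V'$ of $\mathscr V$ had the same dimension, it would give
$$
f^2\geq\psi(V\cap V')\psi(V+V')\geq\omega^2\psi(V)\psi(V')>f^2.
$$
Therefore $\#\mathscr V\leq2n+1$. Also, every $V\in\mathscr V$ has $\Delta(V)\leq(2T)^n$.

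By Lemma \ref{lem:hecke}, applying $\pi_{p,c}$ changes each value of $\psi$ by a factor between $p^{-n/2}$ and $p^{n/2}$. So for $p\in\mathscr P$ the maximum defining $f((\alpha+c)/p,Y_0\sqrt p)$ is attained at $\pi_{p,c}V$ for some $V\in\mathscr V$, whence
$$
f\left(\frac{\alpha+c}p,Y_0\sqrt p\right)^\beta\leq\sum_{V\in\mathscr V}\psi(V)^\beta p^{\beta(\kappa_{p,c}(V)-\frac12\dim V)}.
$$
The exponent of $p$ never exceeds $\beta n/2\leq2$. The major subspaces thus contribute $O(T^2\Psi(\alpha,Y_0)^\beta)$.

Let $V\in\mathscr V$ be any other subspace, of dimension $j$. The last part of Lemma \ref{lem:hecke} gives
$$
\frac1p\sum_{c=0}^{p-1}p^{\beta(\kappa_{p,c}(V)-j/2)}\leq1+\max_c\,p^{\beta(\kappa_{p,c}(V)-j/2)-1}.
$$
This is always at most $1+p$. By Lemma \ref{lem:few} it is at most $2$ for all but $O(1)$ primes $p\in\mathscr P$. Its mean over $\mathscr P$ is therefore $O(\log T)$. Finally, for each $p\in\mathscr P$,
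$$
J(Y_0\sqrt T)\ll J(Y_0\sqrt p)=\int_0^1\frac1p\sum_{c=0}^{p-1}f\left(\frac{\alpha+c}p,Y_0\sqrt p\right)^\beta\dd\alpha,
$$
because the norms at the two levels differ by a factor at most $\sqrt2$. Averaging over $p$ proves \eqref{eq:rec}.

Starting from $Y$, at most $2/\eta$ applications of \eqref{eq:rec} lead to a level $Y_0\in[1,\sqrt T)$, at which $J(Y_0)\leq Y_0^{b}\leq T^2$. Lemma \ref{lem:psi} now yields
$$
\int_0^1\Phi(\alpha,Y)^\beta\dd\alpha\ll\omega^{n^2\beta}\,T^2(\log T)^{2/\eta}\left(1+(AY)^\ve GY^{b-2}/A\right).
$$
The factor in front is $O(T^{4n^2+3})$, and the theorem follows on taking $\eta$ small in terms of $\ve$ and $n$.\qed

\subsection{A single quadric}

For very lopsided boxes we need an asymptotic formula on each fibre. Any polynomial dependence on $Q$ is good enough.

\begin{lem}\label{lem:single}
There are $C,\delta>0$, depending only on $n$, and a number $c(Q)\ll A^C$ such that for all $Y\geq1$,
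$$
\#\{\y\in\ZZ^n:|\y|\leq Y,\ Q(\y)=0\}=c(Q)Y^{n-2}+O(A^CY^{n-2-\delta}).
$$
\end{lem}

\begin{proof}
Since $1\leq|\det M|\leq A^n$, we have $G\leq A^{2n}$. Suppose that $Y\geq(2A)^{2n}$ and $1\leq W\leq Y^{1/10}$. Take as major arcs the points $\alpha=a/q+\gamma/Y^2$ with $q,|\gamma|\leq W$ and $\gcd(a,q)=1$.

If $\Phi(\alpha,Y)>AY^n/W$, apply Lemma \ref{lem:large} with $K=W/A$. The integers $M_{ij}E_{kl}-M_{kl}E_{ij}$ have modulus at most $2AK/Y^2<1$, so $E=(v/d_1)M$ for some $v\in\ZZ$. Then $|\alpha-v/(ud_1)|\leq K/Y^2$ and $ud_1\leq W$, so $\alpha$ lies on a major arc. Lemma \ref{lem:weyl} and Theorem \ref{t:2}, with $b=\frac72$, now show that the minor arcs contribute
$$
\ll Y^{n/2+\ve}(AY^n/W)^{1/2-\beta}(1+GY^{3/2}/A)\ll A^{2n}Y^{n-2+\ve}W^{-1/16}.
$$
On the major arcs we split $\y$ into classes modulo $q$ and replace each sum by an integral, with an error $O(AW^2Y^{n-1})$ in $S_Q(\alpha)$. So the number of zeros is
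$$
Y^{n-2}\big(c_W+O(A^{2n}Y^\ve W^{-1/16})\big),
$$
where $c_W$, the product of the truncated singular series and integral, does not depend on $Y$.

Taking $Y=(2A)^{2n}(2W)^{10}$, we deduce that $c_{W'}-c_W\ll A^{2n+1}W^{-1/17}$ for $W\leq W'\leq2W$. Hence $c_W$ tends to a limit $c(Q)\ll A^{2n+1}$ at the same rate. The choice $W=Y^{1/10}$ proves the lemma for $Y\geq(2A)^{2n}$. For smaller $Y$ it is trivial once $C$ is large enough.
\end{proof}

\section{Nearly degenerate fibres}\label{s:3}

From now on $m,n\geq8$, and implied constants may depend on $F$. Write $F(\x;\y)=\frac12\y^TM(\x)\y$ with $M(\x)$ symmetric, and put
$$
\cA_1=\{\x\in\ZZ^m:\det(F_\x)\neq0\},\qquad\cA_2=\{\y\in\ZZ^n:\det(F_\y)\neq0\}.
$$
Let $d(\x)$ and $s(\x)$ be the quantities $d_{n-3}$ and $s_{n-3}$ for the matrix $M(\x)$. Whether $q\mid d(\x)$ depends only on $\x$ modulo $q$. Fix $C_F\geq1$ with $\|M(\x)\|\leq C_F|\x|^2$. When $|\x|\leq X$ we take $A=C_FX^2$ in \eqref{eq:G}, so that
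$$
G(\x)=C_FX^2d(\x)/s(\x).
$$
We shall show that this is rarely large.

\begin{thm}\label{t:3}
For $1\leq R\leq X$ we have
$$
\#\{\x\in\cA_1:|\x|\leq X,\ G(\x)>R\}\ll X^{m+\ve}R^{-3}.
$$
\end{thm}

\subsection{Local estimates}

We differentiate a matrix along its kernel. Arguments of this type go back to Davenport's work on cubic forms; compare Rydin Myerson \cite{RM}.

Let $B$ be a symmetric matrix of polynomials in $m$ variables over an algebraically closed field $k$ of characteristic different from $2$. Call $B$ \emph{transverse} at $\x\in k^m$ if the quadratic forms $\partial_iB(\x)$ have no common non-trivial zero in $\ker B(\x)$. In that case their restrictions to any $t$-dimensional subspace of $\ker B(\x)$ span a space of dimension at least $t$, since fewer than $t$ quadrics in $\PP^{t-1}$ always meet. The smoothness of $\cX$ implies that $M$ is transverse at every $\x\neq\0$, in characteristic $0$ and in all sufficiently large characteristics.

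Suppose that $B=\left(\begin{smallmatrix}B_1&B_2\\B_2^T&B_3\end{smallmatrix}\right)$ with $B_1$ invertible, and put
$$
P=\begin{pmatrix}-B_1^{-1}B_2\\I\end{pmatrix},\qquad \Sigma=P^TBP=B_3-B_2^TB_1^{-1}B_2.
$$
Since the lower block of $P$ is constant, we have
\begin{equation}\label{eq:schur}
BP=\begin{pmatrix}0\\ \Sigma\end{pmatrix},\qquad\partial_i\Sigma=P^T(\partial_iB)P.
\end{equation}

\begin{lem}\label{lem:codim}
If $B$ is transverse on an open subset of $k^m$, then the points of this subset where $B$ has corank at least $t$ form a set of dimension at most $m-t$.
\end{lem}

\begin{proof}
Consider a point of corank exactly $t'\geq t$. After a constant change of basis, $B_1$ is invertible there and $\Sigma$ has size $t'$. Near this point the locus of corank $t'$ is defined by $\Sigma=0$. At the point itself the columns of $P$ span $\ker B$, so \eqref{eq:schur} shows that the Jacobian of $\Sigma$ has rank at least $t'$.
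\end{proof}

In particular $\det(F_\x)$ is not identically zero, and by symmetry neither is $\det(F_\y)$. We also need a metric version of the lemma.

\begin{lem}\label{lem:measure}
Let $\tau>0$ and let $p$ be a prime. Then
\begin{align*}
\meas\{\x\in\RR^m:\tfrac14\leq|\x|\leq2,\ s(\x)\leq\tau\}&\ll\tau^4,\\
\meas\{\x\in\ZZ_p^m\setminus p\ZZ_p^m:|d(\x)|_p\leq\tau\}&\ll_p\tau^4.
\end{align*}
\end{lem}

\begin{proof}
We treat both cases together, over $\QQ_v=\RR$ or $\QQ_p$. We may assume that $\tau$ is small and ignore the null set $\det M(\x)=0$. Let $\mu_r$ be the largest absolute value of a minor of $M=M(\x)$ of order $r$. On the set in question, $\mu_{n-3}\ll\tau\mu_{n-4}$.

The matrix $M$ can be diagonalised by a change of basis which is bounded and has bounded inverse. Over $\RR$ use an orthogonal matrix. Over $\QQ_p$ complete the square repeatedly, each time using a vector $\mathbf e_i$ or $\mathbf e_i+\mathbf e_j$ at which the form is largest. Hence the leading minor of order $n-4$ of $g^TMg$, which is a polynomial in $g$ of degree at most $2n$, has absolute value $\gg\mu_{n-4}$ at some bounded $g$. Fix a finite subset of $\mathrm{GL}_n(\QQ_v)$ on which no non-zero polynomial of degree at most $2n$ vanishes identically. By equivalence of norms, the minor is $\gg\mu_{n-4}$ for some $g$ in this subset. We may therefore fix $g$, put $B=g^TMg$, and restrict to those $\x$ with $|\det B_1|_v\gg\mu_{n-4}$, where $B_1$ has size $n-4$. Cramer's rule gives $P\ll1$ and $\Sigma\ll\tau$.

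If $\tau$ is small enough, some minor of order $4$ of the Jacobian of $\Sigma$ is $\gg1$. For otherwise \eqref{eq:schur} and compactness would produce $\x\neq\0$ and a matrix $P$ of rank $4$ with $B(\x)P=0$, such that the forms $P^T\partial_iB(\x)P$ span a space of dimension at most $3$. This contradicts transversality.

Fix such a minor. Consider the map which sends $\x$ to the four entries of $\Sigma$ involved, together with the $m-4$ coordinates not involved. On the part of our set where this minor is $\gg1$, the map has Jacobian $\gg1$, its fibres have $O(1)$ points by B\'ezout's theorem, and its image has measure $O(\tau^4)$. The change of variables formula completes the proof.
\end{proof}

\begin{lem}\label{lem:mod}
Let $q$ be a positive integer.
\begin{enumerate}
\item Let $p$ be a prime which is large in terms of $F$, and suppose that $\gcd(\x_0,q)=1$ and $q\mid d(\x_0)$. Then the $\z\in\ZZ^m$ with $pq\mid d(\x_0+q\z)$ lie, modulo $p$, on a variety of dimension at most $m-4$ and degree $O(1)$.
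\item There are $O(q^{m-4+\ve})$ classes $\x$ modulo $q$ with $\gcd(\x,q)=1$ and $q\mid d(\x)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $p\nmid q$, part (1) follows from Lemma \ref{lem:codim} for $M$ modulo $p$. Suppose that $p^e\,\|\,q$ with $e\geq1$. Choose a basis of $\ZZ_p^n$ in which $M(\x_0)=D_1\oplus p^eD_2$, where $D_1,D_2$ are integral and diagonal, and $p^eD_1^{-1}\equiv0\bmod p$. The corresponding blocks of
$$
B=M(\x_0+q\z)=M(\x_0)+q\sum_iz_i\,\partial_iM(\x_0)+q^2M(\z)
$$
satisfy $B_1\equiv D_1$ and $B_2\equiv0$ modulo $p^e$. So $B_1$ has the same elementary divisors as $D_1$, and $B_1^{-1}B_2\equiv0\bmod p$. Thus $B$ is equivalent over $\ZZ_p$ to $B_1\oplus\Sigma$, with
$$
p^{-e}\Sigma\equiv D_2+p^{-e}q\sum_iz_iC_i\pmod p,
$$
where $C_i$ is the lower right block of $\partial_iM(\x_0)$. If $p^{e+1}\mid d(\x_0+q\z)$, this matrix has corank at least $4$ modulo $p$. The $C_i$ have no common non-trivial zero over $\overline{\FF}_p$, because $M$ is transverse at $\x_0$. So the matrix is transverse for all $\z$, and Lemma \ref{lem:codim} gives (1).

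For large $p$, part (1) and induction show that there are at most $(C_0p^{m-4})^e$ classes modulo $p^e$, where $C_0$ depends only on $F$. This is at most $p^{e(m-4+\ve)}$ once $p^\ve\geq C_0$. For each of the finitely many remaining primes, Lemma \ref{lem:measure} gives $O_p(p^{e(m-4)})$ classes. Part (2) follows from the Chinese remainder theorem.
\end{proof}

\subsection{Proof of Theorem \ref{t:3}}

We begin with primitive $\x$ such that $X/2<|\x|\leq X$, and we may assume $R\geq2$. Let $t(\x)$ be the largest power of $2$ not exceeding $C_FX^2/s(\x)$, so that $d(\x)t(\x)>R/2$. Choose $q\mid d(\x)$ and $t\mid t(\x)$ with $qt\leq R/2$ and $qt$ as large as possible. Put
$$
R_1=\frac R{2qt},\qquad H=\frac X{qt},
$$
so that $1\leq R_1\leq H$. By maximality, either $R_1<2$ or there is a prime $p>R_1$ with $pq\mid d(\x)$.

Fix $q$ and $t$. We have $s(\x)\ll X^2/t$, and this remains true throughout any cube of side $X/(4t)$ containing $\x$. By Lemma \ref{lem:measure}, $\x$ lies in one of $O(t^{m-4})$ such cubes. By Lemma \ref{lem:mod} it lies in one of $O(q^{m-4+\ve})$ classes modulo $q$. Within one cube and one class we write $\x=\x_0+q\z$ with $|\z|\leq H$. We claim that the number of relevant $\z$ is
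\begin{equation}\label{eq:cell}
\ll X^\ve H^mR_1^{-3}.
\end{equation}

This is trivial for bounded $R_1$, so we may assume that $p$ exists and is large. For each $p$, Lemma \ref{lem:mod} leaves
$$
\ll(H/p+1)^m\min\{H,p\}^{m-4}\ll H^mp^{-4}+H^{m-4}
$$
values of $\z$. This is acceptable when summed over $R_1<p\leq H$ and over $p\mid q$.

For $p>H$ with $p\nmid q$ we use the argument of Ekedahl's sieve \cite{E}. By Lemma \ref{lem:codim} and Noether normalisation there are independent integral linear forms $\ell_1,\dots,\ell_m$ with the following property. For each $i>m-4$, the ideal of $\ZZ[\x]$ generated by the minors of $M(\x)$ of order $n-3$ contains a polynomial $f_i(\ell_1,\dots,\ell_{m-4},\ell_i)$ with integer coefficients, whose leading coefficient in $\ell_i$ is a non-zero constant. Since $p\mid d(\x)$, the prime $p$ divides the value of every $f_i$ at $\x$. There are $O(H^{m-4})$ vectors $\z$ for which all four values are zero. If the value of $f_i$ is not zero, fix $\ell_1(\z),\dots,\ell_{m-4}(\z),\ell_i(\z)$, in $O(H^{m-3})$ ways. There are then $O(\log X)$ choices for $p$. For each of them the other three $\ell_j(\z)$ lie in $O(1)$ classes modulo $p$, and so take $O(1)$ values. This proves \eqref{eq:cell}.

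Summing over $q$ and the powers of two $t$, we obtain the bound
$$
\ll X^\ve\sum_{q,t}(qt)^{m-4}\left(\frac X{qt}\right)^m\left(\frac{qt}R\right)^3\ll X^{m+\ve}R^{-3}.
$$

In general, write $\x=k\x'$ with $\x'$ primitive and $X/(2L)<|\x'|\leq X/L$, where $L$ is a power of $2$ and $k\leq2L$. Then $G(\x)$ is $L^2$ times the value of $G(\x')$ formed with $X/L$ in place of $X$. Using the bound just proved, which holds trivially if $R/L^2<1$, we get a total
$$
\ll\sum_LL\,(X/L)^{m+\ve}(R/L^2)^{-3}\ll X^{m+\ve}R^{-3},
$$
since $m\geq8$.\qed

\section{Counting on biquadratic hypersurfaces}\label{s:4}

Let $N(X,Y)$ be the number of $(\x,\y)\in\cA_1\times\cA_2$ with $|\x|\leq X$, $|\y|\leq Y$ and $F(\x;\y)=0$. For a box $\cB\subset[-1,1]^n$, define $\widetilde N(X,Y;\cB)$ in the same way, but with $\y$ running over all of $Y\cB\cap\ZZ^n$.

Suppose that $X\leq Y^{4/3}$, and put
$$
\cG=\{\x\in\cA_1:|\x|\leq X,\ G(\x)\leq X^{3/4}\},\qquad S(\alpha)=\sum_{\x\in\cG}S_{F_\x}(\alpha).
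$$
Theorem \ref{t:2} applies to every $\x\in\cG$. By Theorem \ref{t:3} only $O(X^{m-9/4+\ve})$ elements of $\cA_1$ have been discarded. Heath-Brown \cite[Thm.~2]{HB} has shown that a quadratic form of rank at least $3$ in $n$ variables has $O(Y^{n-2+\ve})$ zeros with $|\y|\leq Y$, uniformly in its coefficients. Hence
\begin{equation}\label{eq:circle}
\widetilde N(X,Y;\cB)=\int_0^1S(\alpha)\dd\alpha+O(X^{m-9/4}Y^{n-2+\ve}).
\end{equation}
Theorem \ref{t:3} also gives, for $K\geq1$,
\begin{equation}\label{eq:sumG}
\sum_{\x\in\cG}G(\x)\ll X^{m+\ve},\qquad\sum_{\x\in\cG,\ G(\x)>K}G(\x)\ll X^{m+\ve}K^{-2}.
\end{equation}
Combining \eqref{eq:L1}, \eqref{eq:circle} and \eqref{eq:sumG}, we find that
\begin{equation}\label{eq:upper}
N(X,Y)\ll X^{m-2}Y^{n-2}(XY)^\ve
\end{equation}
for $1\leq X\leq Y$, and so by symmetry for all $X,Y\geq1$.

To get an asymptotic formula, let $\mathfrak M(W)\subset\RR/\ZZ$ be the set of points $\alpha=a/q+\gamma/(XY)^2$ with $q,|\gamma|\leq W$ and $\gcd(a,q)=1$, and let $\mathfrak m(W)$ be its complement. Put $\nu=1/(2n^4)$.

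\begin{lem}\label{lem:minor}
Let $\frac72\leq b\leq4$ and $\vartheta=\frac12-\frac bn$. Put $\Theta=\max\{1,X^2/Y^{b-2}\}$, and assume that $X\leq Y^{4/3}$ and $\Theta\leq K\leq X^\nu$. Then
$$
\int_{\mathfrak m(K^2)}|S(\alpha)|\dd\alpha\ll\Theta K^{-\vartheta}X^{m-2}Y^{n-2+\ve}.
$$
\end{lem}

\begin{proof}
View $n\times n$ matrices as vectors of length $n^2$. Call $\x\in\cG$ \emph{bad} if $G(\x)>K$, or if there is an integer matrix $E$ with
$$
0<|M(\x)\wedge E|\leq2C_FK^2.
$$
There are $O(K^{n^4})$ possibilities for this exterior product, and each confines $M(\x)$ to a two-dimensional space. The matrices $M(\x)$ do not all lie in such a space. Otherwise $F=A_1(\x)B_1(\y)+A_2(\x)B_2(\y)$ for some quadratic forms $A_i,B_i$, and $\cX$ would be singular at their common zeros. So each possibility accounts for $O(X^{m-1})$ vectors $\x$. By \eqref{eq:sumG},
$$
\sum_{\x\text{ bad}}G(\x)\ll X^{m+\ve}K^{-2}+K^{n^4+1}X^{m-1}\ll X^{m+\ve}K^{-2}.
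$$

Write $\Phi_\x$ for the height function of $F_\x$. Suppose that $\x$ is not bad and that $\Phi_\x(\alpha,Y)>Y^n/K$. With $u$ and $E$ as in Lemma \ref{lem:large}, we have
$$
|M(\x)\wedge E|\leq2C_FX^2K/Y^2\leq2C_FK^2.
$$
So the product vanishes, and $E=(v/d_1)M(\x)$ with $v\in\ZZ$. Since $G(\x)\leq K$, we have $d_1\leq K$ and $\|M(\x)\|\geq X^2/K$. Therefore $ud_1\leq K^2$ and $|\alpha-v/(ud_1)|\leq K^2/(XY)^2$, which means that $\alpha\in\mathfrak M(K^2)$.

On $\mathfrak m(K^2)$ we thus have $\Phi_\x\leq Y^n/K$ unless $\x$ is bad, and $\Phi_\x\leq Y^n$ in any case. Theorem \ref{t:2} gives
$$
\int_0^1\Phi_\x(\alpha,Y)^{b/n}\dd\alpha\ll\Theta\,G(\x)X^{-2}Y^{b-2+\ve}.
$$
Writing $\Phi_\x^{1/2}=\Phi_\x^\vartheta\Phi_\x^{b/n}$ in Lemma \ref{lem:weyl}, we conclude that the integral in the statement is
$$
\ll\Theta X^{-2}Y^{n-2+\ve}\Big(K^{-\vartheta}\sum_{\x\in\cG}G(\x)+\sum_{\x\text{ bad}}G(\x)\Big),
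$$
which is satisfactory.
\end{proof}

Next define
$$
S_{a,q}=q^{-m-n}\sum_{\x,\y\bmod q}e(aF(\x;\y)/q),\qquad I_\cB(\gamma)=\int_{[-1,1]^m\times\cB}e(\gamma F(\x;\y))\dd\x\dd\y,
$$
and
$$
\mathfrak S=\sum_{q=1}^\infty\sum_{\substack{a\bmod q\\\gcd(a,q)=1}}S_{a,q},\qquad\mathfrak I(\cB)=\int_\RR I_\cB(\gamma)\dd\gamma,\qquad\sigma=\mathfrak S\,\mathfrak I([-1,1]^n).
$$
Fix $\eta\in(0,\frac14]$, on which $\delta$ and the implied constants may depend, and put
$$
u_1=\begin{cases}1+\nu/72,&n\geq9,\\1-\eta,&n=8.\end{cases}
$$

\begin{lem}\label{lem:box}
Both $\mathfrak S$ and $\mathfrak I(\cB)$ converge absolutely. If $Y^\eta\leq X\leq Y^{u_1}$, then
$$
\widetilde N(X,Y;\cB)=X^{m-2}Y^{n-2}\big(\mathfrak S\mathfrak I(\cB)+O(X^{-\delta})\big),
$$
uniformly in $\cB$.
\end{lem}

\begin{proof}
Let $X,Y\geq2$ and $1\leq W\leq\min\{X,Y\}^{1/2}$, so that the arcs of $\mathfrak M(W)$ are disjoint. Their total length is $O(W^3/(XY)^2)$. The set $\cG$ omits $O(X^{m-1})$ of the vectors with $|\x|\leq X$. Restoring these, splitting into classes modulo $q$ and replacing sums by integrals, we obtain on $\mathfrak M(W)$ the approximation
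\begin{equation}\label{eq:approx}
S(\alpha)=X^mY^n\big(S_{a,q}I_\cB(\gamma)+O(W^2/\min\{X,Y\})\big).
\end{equation}

Given $W\geq1$, first take $X=(2W)^{1/(2\nu)}$ and $Y=X^2$. Apply Lemma \ref{lem:minor} with $b=\frac72$ and $K=W^{1/2}$, so that $\Theta=1$ and $\vartheta\geq\frac1{16}$. Using \eqref{eq:approx} on $\mathfrak M(2W)\setminus\mathfrak M(W)$, we deduce that
\begin{equation}\label{eq:tail}
\sum_{q,a}\int_{W<\max\{q,|\gamma|\}\leq2W}|S_{a,q}I_\cB(\gamma)|\dd\gamma\ll W^{-1/33}.
\end{equation}
The terms with $q=1$ show that $\mathfrak I(\cB)$ converges absolutely. Taking $\cB=[-1,1]^n$ and $\gamma$ near $0$ shows the same for $\mathfrak S$.

Now let $X,Y$ be large and as in the statement, and take $K=X^\nu$ and $W=K^2$. By \eqref{eq:approx} and \eqref{eq:tail}, the major arcs give the asserted main term with an acceptable error. If $n\geq9$, use Lemma \ref{lem:minor} with $b=4$. Then $\vartheta\geq\frac1{18}$ and $\Theta\leq X^{\nu/36}$, so that $\Theta K^{-\vartheta}\leq X^{-\nu/36}$. If $n=8$, use $b=4-2\eta$, for which $\Theta=1$ and $\vartheta=\eta/4$. Since $X\geq Y^\eta$, the factors $Y^\ve$ here and in \eqref{eq:circle} are harmless.
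\end{proof}

It remains to impose the condition $\y\in\cA_2$ and to allow small $X$. Let $D(\y)=\det(F_\y)$, a non-zero form of degree $2m$. For $\x\in\cA_1$ let $N_\x(Y)$ be the number of $\y\in\cA_2$ with $|\y|\leq Y$ and $F_\x(\y)=0$.

\begin{lem}\label{lem:fibre}
There are $C,\delta_1>0$ and numbers $c(\x)\ll|\x|^C$ such that
$$
N_\x(Y)=c(\x)Y^{n-2}+O(|\x|^CY^{n-2-\delta_1})
$$
for all $\x\in\cA_1$ and $Y\geq1$.
\end{lem}

\begin{proof}
If $F_\x$ divides $D$, then $N_\x(Y)=0$ and we take $c(\x)=0$. Otherwise we argue as in \cite{BH}. The cone $F_\x=D=0$ has pure dimension $n-2$ and bounded degree. None of its components is linear, since a non-singular quadratic form in $n\geq5$ variables cannot vanish on a subspace of codimension $2$. By Pila \cite{Pi}, an irreducible affine variety of dimension $k$ and degree $e$ has $O_{n,e,\ve}(Y^{k-1+1/e+\ve})$ integer points with $|\y|\leq Y$. So the cone has $O(Y^{n-5/2+\ve})$ such points, and Lemma \ref{lem:single} applies.
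\end{proof}

\begin{lem}\label{lem:all}
If $1\leq X\leq Y^{u_1}$, then
$$
N(X,Y)=X^{m-2}Y^{n-2}\big(\sigma+O(X^{-\delta})\big).
$$
\end{lem}

\begin{proof}
Decreasing $\eta$ only strengthens the claim, so we may assume $(C+3)\eta\leq\delta_1$.

Suppose first that $X\geq Y^\eta$. In view of Lemma \ref{lem:box}, we must bound the number of solutions with $D(\y)=0$. Let $s'(\y)$ be the singular value $s_{m-3}$ of the Hessian of $F_\y$. This Hessian has two eigenvalues of the same sign and of modulus at least $s'(\y)$. Integrating first over the corresponding plane, we get
$$
\meas\{\x\in[-1,1]^m:|F(\x;\y)|\leq\tau\}\ll\tau/s'(\y).
$$
Fourier inversion with the Fej\'er kernel therefore gives
$$
\mathfrak I(\cB)=\lim_{\tau\downarrow0}\int_{[-1,1]^m\times\cB}\tau^{-2}\max\{0,\tau-|F|\}\dd\x\dd\y\ll\int_\cB\frac{\mathrm d\y}{s'(\y)}.
$$
Moreover $1/s'$ is square-integrable on $[-1,1]^n$. This follows from Lemma \ref{lem:measure}, with the roles of $\x$ and $\y$ reversed, since $s'$ is homogeneous of degree $2$ and $n>4$.

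Cut $[-1,1]^n$ into $R^n$ equal cubes. Those which meet $D=0$ lie in a set $|D|\ll1/R$, whose measure is $O(R^{-1/(2m)})$. Apply Lemma \ref{lem:box} to each of them, and then Cauchy's inequality. The number of solutions with $D(\y)=0$ is seen to be
$$
\ll X^{m-2}Y^{n-2}\big(R^{-1/(4m)}+R^nX^{-\delta}\big),
$$
which is acceptable if $R$ is a small power of $X$.

If $X\leq Y^\eta$, then Lemma \ref{lem:fibre} gives
$$
Y^{2-n}N(X,Y)=\sum_{\x\in\cA_1,\ |\x|\leq X}c(\x)+O(X^{m-3}).
$$
The sum does not depend on $Y$. As in \cite{S,BH}, we evaluate it by taking $Y=X^{1/\eta}$ and using the first case.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:1} and \ref{t:8}]
Let $N^*(X,Y)$ be defined like $N(X,Y)$, but with $\x$ and $\y$ primitive. Then
$$
N^*(X,Y)=\sum_{k,l}\mu(k)\mu(l)N(X/k,Y/l).
$$
Under the hypotheses of Theorem \ref{t:1}, Lemma \ref{lem:all} and its counterpart with the factors exchanged together cover all $X,Y\geq1$, provided that $\eta$ is small. Hence
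\begin{equation}\label{eq:prim}
N^*(X,Y)=X^{m-2}Y^{n-2}\big(\sigma^*+O(X^{-\delta}+Y^{-\delta})\big),\qquad\sigma^*=\frac\sigma{\zeta(m-2)\zeta(n-2)}.
\end{equation}
If $m=n=8$, then \eqref{eq:prim} still holds for $X\leq Y^{1-\eta}$. Indeed, the terms with $l\leq Y^{\eta/2}$ are covered by Lemma \ref{lem:all} with $\eta/2$ in place of $\eta$, and the others are negligible by \eqref{eq:upper}.

Similarly, Lemma \ref{lem:fibre} holds for primitive $\y$ with $c^*(\x)=c(\x)/\zeta(n-2)$ in place of $c(\x)$. Letting $Y\to\infty$ in \eqref{eq:prim}, we find that
\begin{equation}\label{eq:csum}
\sum_{\substack{\x\in\cA_1\text{ primitive}\\|\x|\leq X}}c^*(\x)=\sigma^*X^{m-2}+O(X^{m-2-\delta}).
\end{equation}

Put $h_1=|\x|^{m-2}$ and $h_2=|\y|^{n-2}$. Take $\lambda=\frac12$ for Theorem \ref{t:1}, and $\lambda<\frac12$ for Theorem \ref{t:8}. Let $T_1$ be the number of primitive solutions in $\cA_1\times\cA_2$ with $h_1h_2\leq B$ and $h_1\leq B^\lambda$. If $\lambda_0\in(0,\lambda)$ is small enough, then Lemma \ref{lem:fibre}, \eqref{eq:csum} and partial summation show that the range $h_1\leq B^{\lambda_0}$ contributes
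$$
B\sum_{h_1\leq B^{\lambda_0}}\frac{c^*(\x)}{h_1}+O(B^{1-\delta})=\lambda_0\sigma^*B\log B+c_1B+O(B^{1-\delta}),
$$
for some constant $c_1$.

Divide the remaining range at the points $v_i=B^{\lambda_0}e^{i\xi}$, where $0<\xi<1$ and $(\lambda-\lambda_0)\xi^{-1}\log B$ is an integer. On $v_i<h_1\leq v_{i+1}$ we get lower and upper bounds by replacing the condition $h_1h_2\leq B$ with $h_2\leq B/v_{i+1}$ and $h_2\leq B/v_i$, respectively. By \eqref{eq:prim}, both bounds are
$$
\sigma^*B\xi+O(B\xi^2+B^{1-\delta}).
$$
Choosing $\xi\asymp B^{-\delta/2}$ and summing over $i$, we arrive at
$$
T_1=\lambda\sigma^*B\log B+c_1B+O(B^{1-\delta}).
$$
The same holds, with another constant $c_2$, for the count $T_2$ in which $h_2\leq B^\lambda$.

Every point of $U(\QQ)$ has four primitive representatives. For $\lambda=\frac12$, the solutions counted by both $T_1$ and $T_2$ number $\sigma^*B+O(B^{1-\delta})$, by \eqref{eq:prim}. Therefore
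$$
N_U(B)=\tfrac14\sigma^*B\log B+\tfrac14(c_1+c_2-\sigma^*)B+O(B^{1-\delta}).
$$
Since $\mathfrak S$ converges absolutely, it is the product of the $p$-adic densities, and Schindler's computation \cite[\S3]{S} identifies $\sigma^*/4$ with Peyre's constant $c$. This proves Theorem \ref{t:1}.

For $m=n=8$ and $\lambda<\frac12$, the overlap of $T_1$ and $T_2$ is $O(B^{2\lambda+\ve})$, by \eqref{eq:upper}. This gives the first assertion of Theorem \ref{t:8}, and the lower bound follows on letting $\lambda\to\frac12$. The upper bound comes from summing \eqref{eq:upper} over dyadic boxes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} V. Blomer and J. Br\"udern, Counting in hyperbolic spikes: the diophantine analysis of multihomogeneous diagonal equations. {\em J. reine angew. Math.} {\bf 737} (2018), 255--300.

\bibitem{BHB} T.D. Browning and D.R. Heath-Brown, Density of rational points on a quadric bundle in $\PP^3\times\PP^3$. {\em Duke Math. J.} {\bf 169} (2020), 3099--3165.

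\bibitem{BH} T.D. Browning and L.Q. Hu, Counting rational points on biquadratic hypersurfaces. {\em Adv. Math.} {\bf 349} (2019), 920--940.

\bibitem{BV} T.D. Browning and M. Verzobio, Towards linear growth for biprojective hypersurfaces of small dimension. arXiv:2610.13163.

\bibitem{BGHM} P. Buterus, F. G\"otze, T. Hille and G. Margulis, Distribution of values of quadratic forms at integral points. {\em Invent. Math.} {\bf 227} (2022), 857--961.

\bibitem{E} T. Ekedahl, An infinite version of the Chinese remainder theorem. {\em Comment. Math. Univ. St. Paul.} {\bf 40} (1991), 53--59.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. {\em Ann. of Math.} {\bf 147} (1998), 93--141.

\bibitem{FMT} J. Franke, Y.I. Manin and Y. Tschinkel, Rational points of bounded height on Fano varieties. {\em Invent. Math.} {\bf 95} (1989), 421--435.

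\bibitem{G} F. G\"otze, Lattice point problems and values of quadratic forms. {\em Invent. Math.} {\bf 157} (2004), 195--226.

\bibitem{HB} D.R. Heath-Brown, The density of rational points on curves and surfaces. {\em Ann. of Math.} {\bf 155} (2002), 553--595.

\bibitem{Ho} L. Hochfilzer, Systems of bihomogeneous forms of small bidegree. arXiv:2305.16159.

\bibitem{IS} H. Iwaniec and P. Sarnak, $L^\infty$ norms of eigenfunctions of arithmetic surfaces. {\em Ann. of Math.} {\bf 141} (1995), 301--320.

\bibitem{KY} W. Kim and K. Yeon, On systems of quadratic forms in many variables. arXiv:2611.40098.

\bibitem{P} E. Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano. {\em Duke Math. J.} {\bf 79} (1995), 101--218.

\bibitem{Pi} J. Pila, Density of integral and rational points on varieties. {\em Ast\'erisque} {\bf 228} (1995), 183--187.

\bibitem{RM} S.L. Rydin Myerson, Systems of cubic forms in many variables. {\em J. reine angew. Math.} {\bf 757} (2019), 309--328.

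\bibitem{S} D. Schindler, Manin's conjecture for certain biprojective hypersurfaces. {\em J. reine angew. Math.} {\bf 714} (2016), 209--250.

\end{thebibliography}

\end{document}
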